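# Hadamard matrices exist for almost all multiples of $2^{25}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Hadamard matrix of order $2^{25}n$ exists for all $n$ outside a set of density zero. In particular, the orders of Hadamard matrices have positive lower density. Equivalently, two-level orthogonal arrays of strength 2 attain the Rao bound for a positive proportion of all run sizes. We also show that a Hadamard matrix of order $4p$ exists for almost all primes $p\equiv1\pmod{2^{25}}$.

## 1. Introduction

Rains, Sloane and Stufken [RSS] ask which parameter sets occur for orthogonal arrays of strength 2 with a prescribed number $N$ of runs. The basic case is the set $(N,2^{N-1})$, which meets the Rao bound. For $N\ge4$ it occurs exactly when $N$ is a *Hadamard order*, that is, when some $N\times N$ matrix $H$ with entries $\pm1$ satisfies $HH^T=NI$. The Hadamard conjecture says that every multiple of 4 is a Hadamard order. To my knowledge, it has remained open even whether the Hadamard orders have positive density.

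### Previous results

- Paley [P] constructed $\gg x/\log x$ Hadamard orders up to $x$. De Launey and Gordon [dLG] showed that Kronecker products give at least $(x/\log x)\exp((0.8178\ldots+o(1))(\log\log\log x)^2)$ orders, and that the other constructions then known do not improve this.
- Seberry [S] proved that $2^tv$ is a Hadamard order for every odd $v$ once $t\ge 2\log_2v+O(1)$. Craigen [C] reduced the coefficient to $3/8$, and Du and Jiang [DJ] to $3/20$. One can take $t=o(\log v)$; see [Y, §3]. De Launey [dL] had earlier obtained $t=2+\lfloor\varepsilon\log_2v\rfloor$ for a positive proportion of $v$.
- The strongest bound announced for all $v$ is Kolpakov's $t\le 2^{O(3^{\log^*v})}$, reported in [DKKOS, §5]. This bound tends to infinity, so it guarantees only a set of orders of density zero.
- Young [Y] recently constructed $N-O(N^{3/4})$ orthogonal rows for every multiple $N$ of 4. These are partial Hadamard matrices.

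The survey [EKLO] asks whether some infinite arithmetic progression consists of Hadamard orders (Problem 12), and whether $t$ can be bounded by an absolute constant. We answer both questions up to an exceptional set of density zero.

### New results

There is an absolute constant $\eta>0$ for which the following two theorems hold.

**Theorem A.** *For all but $O(x/(\log x)^{\eta})$ integers $n\le x$, there is a Hadamard matrix of order $2^{25}n$. Hence the Hadamard orders have lower density at least $2^{-25}$.*

**Theorem B.** *For all but $O(x/(\log x)^{1+\eta})$ primes $p\le x$ with $p\equiv1\pmod{2^{25}}$, there is a Hadamard matrix of order $4p$.*

The exponent 25 is not optimized. We do not remove the exceptional set, and the method does not reach almost all multiples of 4.

For the mixed-level arrays of [RSS] we obtain the following.

**Corollary.** *Fix Hadamard orders $s_1,\dots,s_v\ge2$, for example powers of two. For almost all multiples $N$ of $2^{25}s_1\cdots s_v$, there is an $N$-run array of strength 2 that meets the Rao bound and consists of factors at $s_1,\dots,s_v$ levels together with two-level factors.*

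*Proof.* Take the Kronecker product of normalized Hadamard matrices of orders $s_1,\dots,s_v$ and $N/(s_1\cdots s_v)$. Delete the constant column. For each $j\le v$, replace the $s_j-1$ columns depending only on the $j$th coordinate of the run by that coordinate itself. Every remaining sign column is orthogonal to all functions of that coordinate, so the array has strength 2. It has $N-1$ degrees of freedom. ∎

### Outline

We work with polynomial matrices called *multipliers*. A multiplier of length $L$ and size $K$ turns a Hadamard matrix of order $K$ into one of order $KL$. Multipliers of the same length can be combined by direct sum. So two multipliers whose sizes have a bounded greatest common divisor give multipliers of all large sizes in an arithmetic progression.

Sections 2 and 3 construct the multipliers. Call an odd prime $p$ *good* if $4p$ is a Hadamard order. The multipliers show that $2^{25}n$ is a Hadamard order whenever $n$ has three good prime factors of suitable sizes (Lemma 13).

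We therefore need many good primes. By a theorem of Miyamoto, $p$ is good if $p-1$ is a Hadamard order. Sections 4 and 5 give a second criterion that needs only *one* good prime factor of $p-1$. This yields a linear growth inequality for the reciprocal sum of the good primes, which amplifies the small initial supply coming from Paley matrices.

The shape of Kolpakov's bound suggested using sums of a few highly factorable lengths. I know that work only through the accounts in [DKKOS] and [Y], and its results are not used here.

### Quoted results

We use the following matrix facts.

- If $h$ is a Hadamard order, so is $2h$.
- (Paley [P].) For each odd prime power $q$ there is a conference matrix $C$ of order $q+1$: it has zero diagonal, all other entries $\pm1$, and $CC^T=qI$. If $q\equiv1\pmod4$, then $2(q+1)$ is a Hadamard order.

From number theory we use Mertens' estimates, the prime number theorem for a fixed progression, the divisor bound $\sum_{n\le t}\tau(n)^2\le t(1+\log t)^3$, and the four results below. For a finite set $E$ of positive integers, write $\sigma(E)=\sum_{d\in E}1/d$.

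**Three primes theorem** [Ay]. Every large integer congruent to $3\bmod4$ is a sum of three primes congruent to $1\bmod 4$.

**Linnik's theorem** [IK, Ch. 18]. Every reduced class modulo $M\ge2$ contains a prime at most $M^{O(1)}$.

**Bombieri–Vinogradov theorem** [IK, Ch. 17]. We need only
$$\sum_{M\le x^{1/3}}\left|\#\{x<p\le2x:p\equiv1\ (M)\}-\frac1{\varphi(M)}\int_x^{2x}\frac{dt}{\log t}\right|\ll\frac{x}{(\log x)^{10}}.$$

**Upper bound sieve** [HR, Theorem 2.2]. There is an absolute constant $C_1\ge1$ such that, for large $x$, any set $E$ of primes at most $x^{1/10}$, and any even $M\le x^{1/2}$,
$$\#\{m\le2x: m\text{ has no prime factor in }E\}\le C_1xe^{-\sigma(E)},\tag{1}$$
$$\#\{x<p\le2x: p=Mm+1,\ m\text{ has no prime factor in }E\}\le \frac{C_1xe^{-\sigma(E)}}{\varphi(M)\log x}.\tag{2}$$
For (2), sift $m\le 2x/M$ by the primes $r\le x^{1/10}$, removing the class $-M^{-1}$ if $r\nmid M$ and the class $0$ if $r\in E$.

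## 2. Multipliers and codes

For a matrix $A$ of real Laurent polynomials, let $A^*$ be its transpose with every variable inverted. A *sign polynomial of length $\ell$* has the form $\sum_{0\le j<\ell}\pm z^j$. Length $0$ means the zero polynomial.

A **code of length $\ell$ and size $k$** is a $k\times k$ matrix $A$ of sign polynomials of length $\ell$ with $AA^*=k\ell I$. These are the binary complete complementary codes of [SH]. A code of length 1 is a Hadamard matrix.

A **multiplier of shape $(a,b)$ and size $k$** is a $k\times k$ matrix
$$U(z,w)=\sum_{0\le i<a}\ \sum_{0\le j<b}U_{ij}z^iw^j,\qquad UU^*=abI,$$
in which every row of every $U_{ij}$ has exactly one nonzero entry, equal to $\pm1$. There is no such condition on the columns.

A multiplier of **length $a$** is one of shape $(a,1)$ or, after renaming the variable, $(1,a)$. The substitution $w=z^a$ turns shape $(a,b)$ into length $ab$.

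**Lemma 1.**

1. *If multipliers of a given shape exist with sizes $k$ and $k'$, then they exist with every size $K\ge kk'$ divisible by $\gcd(k,k')$.*
2. *Multipliers of size $k$ with shape $(a,b)$ and with length $c$ give one of size $k$ and shape $(a,bc)$. In particular, the lengths available at a given size are closed under multiplication.*
3. *A multiplier of shape $(a,b)$ and a code of length $J$, both of size $k$, give a code of length $bJ$ and size $ak$. In particular, if $K$ is a Hadamard order and there is a multiplier of length $L$ and size $K$, then $KL$ is a Hadamard order.*
4. *There is a multiplier of length 2 with every even size. If $h\ge4$ is a Hadamard order, there is a multiplier of length $h/2$ and size $h$.*

*Proof.* (1) Such a $K$ is a nonnegative integer combination of $k$ and $k'$. Take a direct sum.

(2) Take $U(z,w)V(w^b)$. Matrices with a single nonzero entry $\pm1$ in each row are closed under multiplication.

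(3) Let $A=\sum_tA_tz^t$ be the code and $\Pi$ the cyclic permutation matrix of order $a$. Put
$$B=U(\Pi,z^J)\,(A\otimes I_a)=\sum_{j,t}\Big(\sum_iU_{ij}A_t\otimes\Pi^i\Big)z^{jJ+t}.$$
Each $U_{ij}A_t$ has all entries $\pm1$, and the supports of the $\Pi^i$ partition the $a\times a$ square. So the entries of $B$ are sign polynomials of length $bJ$. Since $\Pi^T=\Pi^{-1}$, we have $BB^*=ab\cdot kJ\,I$.

(4) For length 2, use direct sums of $\begin{pmatrix}1&z\\1&-z\end{pmatrix}$. For length $h/2$ we use Agaian's splitting [Ag]. Pair the columns of a Hadamard matrix, and replace the $j$th pair $c,c'$ by $z^j(c+c')/2$ and $z^j(c-c')/2$, for $0\le j<h/2$. In each row exactly one entry of each new pair is nonzero, and $UU^*=(h/2)I$. ∎

The next lemma adds lengths. It uses the standard recursion for complex orthogonal designs, in the spirit of Craigen's signed group construction [C].

**Lemma 2.** *For $1\le i\le s$, let $A_i$ be a $k\times k$ matrix of sign polynomials of length $\ell_i\ge0$, and put $\ell=\sum\ell_i>0$. Suppose that $A_iA_i^*=\lambda_iI$ for scalar Laurent polynomials $\lambda_i$ with $\sum\lambda_i=k\ell$. Then there is a multiplier of shape $(\ell,2k)$ and size $(2k)^s$.*

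The hypothesis holds, in particular, when all the $A_i$ are codes.

*Proof.* We temporarily allow half-integer exponents. Split the symmetric set
$$\mathcal I=\{-\tfrac{\ell-1}2,\,-\tfrac{\ell-1}2+1,\,\dots,\,\tfrac{\ell-1}2\}$$
into consecutive intervals $\mathcal I_1,\dots,\mathcal I_s$ of sizes $\ell_1,\dots,\ell_s$. Multiply each nonzero $A_i$ by a power of $z$ so that its exponents form $\mathcal I_i$. Define matrices indexed by $(\mathbb Z/k)^s$:
$$F_i=w^{k/2}\;I_k\otimes\cdots\otimes A_i\otimes\cdots\otimes I_k,$$
with $A_i$ in position $i$. Since $A_i$ is square, $F_iF_i^*=F_i^*F_i=\lambda_iI$. For $j\ne i$, the matrix $F_i$ commutes with $F_j$ and $F_j^*$.

Put
$$\Gamma_1=F_1,\qquad \Gamma_i=\begin{pmatrix}\Gamma_{i-1}&I\otimes F_i\\-I\otimes F_i^*&\Gamma_{i-1}^*\end{pmatrix}.$$
By induction, $\Gamma_i\Gamma_i^*=\Gamma_i^*\Gamma_i=(\lambda_1+\dots+\lambda_i)I$. Also, for each $j\le i$, every block row and block column of $\Gamma_i$ contains exactly one of $\pm F_j,\pm F_j^*$, and all other blocks are zero.

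Let $\Gamma=\Gamma_s$ and $\overline\Gamma=\Gamma(z^{-1},w^{-1})$, without transposition. The matrix
$$V=\begin{pmatrix}\Gamma&\overline\Gamma\\\Gamma&-\overline\Gamma\end{pmatrix}$$
has size $2^sk^s$ and satisfies $VV^*=2k\ell I$.

Give a column of $V$ the *colour* $c\in\{0,\dots,k-1\}$ congruent to the sum of the coordinates of its index in $(\mathbb Z/k)^s$. If $\ell_i>0$, each row of $F_i$ or $F_i^*$ has exactly one nonzero entry of each colour. The monomials in that entry are $z^aw^{k/2}$ with $a\in\mathcal I_i$ in the case of $F_i$, and their inverses in the case of $F_i^*$. Whichever family occurs in a row of $\Gamma$, the other occurs in the same row of $\overline\Gamma$.

Since $\mathcal I=-\mathcal I$, it follows that in every row of $V$ each monomial $z^aw^{\pm k/2}$ with $a\in\mathcal I$ occurs exactly once in each colour, with coefficient $\pm1$.

Now multiply each column of colour $c$ by $z^{(\ell-1)/2}w^{k/2+c}$. This preserves $VV^*$. Every row then contains each $z^iw^j$ with $0\le i<\ell$ and $0\le j<2k$ exactly once. ∎

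Let $S(Y)$ be the set of all products, including the empty product 1, of the number 2 and the numbers
$$q+1\le Y,\qquad q\equiv1\pmod4\text{ a prime power}.$$
Factors may be repeated.

**Lemma 3.** *If $4\mid k$ and $k\ge Y^3$, then every element of $S(Y)$ is the length of a multiplier of size $k$.*

*Proof.* The identity matrix has length 1. By parts (2) and (4) of Lemma 1, it suffices to treat a generator $d=q+1=2m$, where $m\ge3$ is odd. Paley's theorem and Lemma 1(4) give a multiplier of length $d$ and size $2d\equiv4\pmod8$.

For a second size we use Golay pairs [G]. Start from $(1,1)$ and repeatedly replace a pair $(f,g)$ of length $n$ by $(f+z^ng,\,f-z^ng)$. For each $a\ge1$ this gives two sign polynomials of length $2^{a-1}$ with $ff^*+gg^*=2^a$. Take such a pair for each term $2^a>1$ in the binary expansion of $m$, together with the polynomial 1. We obtain $s$ sign polynomials of total length $m$, with
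$$\sum ff^*=m,\qquad 3\le s\le1+2\log_2m.$$
Lemma 2 for $1\times1$ matrices gives a multiplier of length $2m=d$ and size $2^s\le d^2/2$.

The two sizes have greatest common divisor 4 and product at most $d^3\le k$. Apply Lemma 1(1). ∎

We include a short proof of Miyamoto's theorem.

**Lemma 4** (Miyamoto [M]). *If $p$ is an odd prime and $p-1$ is a Hadamard order, then $4p$ is a Hadamard order.*

*Proof.* Let $H$ be a Hadamard matrix of order $p-1$ and $C$ a conference matrix of order $p+1$. The matrix
$$W=C\oplus C\oplus\begin{pmatrix}I&H\\-H^T&I\end{pmatrix}$$
has order $4p$ and satisfies $WW^T=pI$. Take disjoint lists $X_1,X_2$ of $p-1$ labels each, and two further labels $a,b$. Label the three summands as follows.

| Summand | Rows | Columns |
|---|---|---|
| first | $X_1,a,b$ | $X_1,a,b$ |
| second | $X_2,a,b$ | $X_2,b,a$ |
| third | $X_1,X_2$ | $X_1,X_2$ |

Each label belongs to two rows and two columns. Each pair of a row label and a column label carries exactly one nonzero entry. Grouping equal labels therefore divides $W$ into $2\times2$ blocks, each with a single nonzero entry $\pm1$. Multiplying on both sides by $I_{2p}\otimes\begin{pmatrix}1&1\\1&-1\end{pmatrix}$ gives a Hadamard matrix. ∎

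## 3. Sums of elements of $S(Y)$

**Proposition 5.**

(a) *For every $\kappa\ge2$ there is an $s$ such that, for all large $Y$, every integer $0\le\ell\le\exp((\log Y)^\kappa)$ is a sum of at most $s$ elements of $S(Y)$.*

(b) *For all large $Y$, every even $\ell$ with $Y\le\ell\le\exp((\log Y)^{4/3})$ is a sum of seven elements of $S(Y)$.*

The proof uses a bilinear exponential sum, as in the work of Balog and Sárközy on smooth numbers [BS]. Fix $\kappa\ge2$, let $Y$ be large in terms of $\kappa$, and put $\theta=(\log Y)^{-1/2}$.

**Lemma 6.** *If $Y^{1/3}\le X\le\exp((\log Y)^\kappa)$, then $|S(Y)\cap[1,X]|\ge X^{1-\theta}$.*

*Proof.* Put $r=\lceil\log X/\log Y\rceil$ and $Z=X^{1/r}$. Then $r\le(\log Y)^\kappa$ and $Y^{1/3}\le Z\le Y$. Let $\Omega$ count prime factors with multiplicity. We have
$$\sum_{n\le Z}(3/2)^{\Omega(n)}\le Z\prod_{p\le Z}\Big(1-\frac3{2p}\Big)^{-1}\ll Z(\log Z)^{3/2}.$$
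Since $10\log(3/2)>4$, only $O(Z/(\log Z)^2)$ integers $n\le Z$ have $\Omega(n)>10\log\log Z$. Hence at least $Z/(3\log Z)$ generators $q+1\le Z$ have $\Omega(q+1)\le10\log\log Z$.

Multiply $r$ of these generators. A product $n$ arises from at most $r^{\Omega(n)}$ ordered tuples. So the number of distinct products is at least
$$\left(\frac{Z}{3\log Z\cdot r^{10\log\log Z}}\right)^r.$$
The logarithm of the denominator is $O_\kappa((\log\log Y)^2)$, which is less than $\theta\log Z$. ∎

**Lemma 7.** *Let $\ell$ be an integer with $Y/2\le\ell\le\exp((\log Y)^\kappa)$. There is a power of two $W$, with $2\le W\le\ell^{8\theta}$, having the following property. For every complete residue system $R\subset[0,\ell/8]$ modulo $W$, we can write*
$$\ell=\rho+c_1+c_2+c_3+2^jv,$$
*where $\rho\in R$, $c_i\in S(Y)$, $j\ge0$, and $v$ is odd with $\ell^\theta\le v\le\ell^{8\theta}$.*

*Proof.* Put $X=(\ell/8)^{1/2}$, $y=X^\theta$ and $P=S(Y)\cap[1,X]$. By Lemma 6, $|P|\ge X/y$. Note that $y\ge\exp(\frac13\sqrt{\log Y})$, which exceeds any fixed power of $\log X$.

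Let $W$ be the least power of two that is at least $y^{14}$. Let $Q$ be the greatest power of two that is at most $X^2/y^{14}$. Then $W\le Q$ and $W\le\ell^{8\theta}$. With $e(t)=e^{2\pi it}$, define
$$f(t)=\frac1{|P|^2}\sum_{a,b\in P}e(tab/Q),\qquad g(t)=\frac1W\sum_{\rho\in R}e(t\rho/Q).$$

Suppose that $t/Q$ has denominator $Q'>1$ in lowest terms. If $Q'\le W$, then $Q'\mid W$ and $g(t)=0$.

If $Q'>W$, let $\nu(a)$ count the elements of $P$ congruent to $a$ modulo $Q'$. The matrix $(e(tab/Q))_{a,b\bmod Q'}$ is $\sqrt{Q'}$ times a unitary matrix, and $\sum\nu(a)^2\le(X/Q'+1)|P|$. Therefore
$$|f(t)|\le\frac{X/\sqrt{Q'}+\sqrt{Q'}}{|P|}\le y\Big(W^{-1/2}+\frac{\sqrt Q}{X}\Big)\le2y^{-6}.$$

Each class modulo $Q$ contains at most $2X^2/Q$ positive integers up to $X^2$. Parseval's identity and Cauchy–Schwarz give
$$\sum_{t\bmod Q}|f(t)|^2\le\frac{Q}{|P|^4}\cdot\frac{2X^2}{Q}\sum_{n\le X^2}\tau(n)^2\le2y^4(1+2\log X)^3.$$
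Consequently
$$\sum_{t\not\equiv0}|g(t)f(t)^3|\le4y^{-2}(1+2\log X)^3<1=g(0)f(0)^3.$$

By Fourier inversion, every class modulo $Q$ contains a sum $\rho+a_1b_1+a_2b_2+a_3b_3$ with $\rho\in R$ and $a_i,b_i\in P$. Choose such a sum in the class of $\ell-Q/2$, and put $c_i=a_ib_i$. The sum is at most $4X^2=\ell/2$. Hence
$$\ell-\rho-c_1-c_2-c_3=(Q/2)v$$
with $v$ odd and $\ell/Q\le v\le2\ell/Q$. Thus $8y^{14}\le v\le32y^{14}$, which implies the stated bounds. ∎

*Proof of Proposition 5.* By the three primes theorem, there is an absolute constant $C_0$ such that every integer congruent to $2\bmod4$ in $[C_0,Y]$ is a sum of three elements of $S(Y)$. Since $1\in S(Y)$, every integer in $[0,Y]$ is a sum of $O(1)$ elements.

(a) If $\ell>Y$, apply Lemma 7 with $R=\{0,\dots,W-1\}$. Since $2^jS(Y)\subset S(Y)$, it remains to represent $\rho$ and $v$. Both are at most $\exp((\log Y)^{-1/3}\log\ell)$. Repeat the argument on these numbers. After at most $\lceil3\kappa\rceil$ rounds all remaining numbers are at most $Y$. The total number of summands is bounded in terms of $\kappa$.

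(b) Apply Lemma 7 to $\ell/2$, with $\kappa=2$. Here $\ell^{8\theta}=Y^{o(1)}$, while $(\ell/2)^\theta\to\infty$.

We choose $R$ as follows. Write each integer in $[1,W]$ as $2^ab$ with $b$ odd. Linnik's theorem gives a prime $q\equiv2b-1\pmod{2W}$ with $q=Y^{o(1)}$, and then $q\equiv1\pmod4$. Represent the class of $2^ab$ by $\rho=2^a(q+1)/2$. Then $\rho=Y^{o(1)}\le\ell/16$ and $2\rho\in S(Y)$.

The lemma gives
$$\ell=2\rho+2c_1+2c_2+2c_3+2^j(2v),$$
with $2v\equiv2\pmod4$ and $C_0\le2v\le Y$. The last term is a sum of three elements of $S(Y)$. ∎

**Corollary 8.**

(a) *For each $\kappa\ge2$ there is an integer $s(\kappa)\ge6$ such that the following holds for all large multiples $k$ of 4. Suppose there are codes of size $k$ with positive lengths $J$ and $J'$. If*
$$\gcd(J,J')\mid\ell,\qquad JJ'\le\ell\le\exp((\log k)^\kappa),$$
*then there is a multiplier of shape $(\ell,2k)$ and size $(2k)^{s(\kappa)}$.*

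(b) *If $k$ is a large Hadamard order and $\ell$ is even with $k\le\ell\le\exp((\log k)^{1.3})$, then there is a multiplier of shape $(\ell,2k)$ and size $(2k)^7$.*

*Proof.* Put $Y=k^{1/3}$. By Lemma 3 and Lemma 1(3), a code of size $k$ and length $J$ gives codes of size $k$ and length $bJ$ for all $b\in S(Y)$.

For (a), write $\ell=aJ+a'J'$ with integers $a,a'\ge0$. Apply Proposition 5(a), with exponent $\kappa+1$, to $a$ and $a'$. This expresses $\ell$ as a sum of boundedly many lengths of codes of size $k$. Pad with codes of length zero and apply Lemma 2.

For (b), take $J=1$ and use Proposition 5(b) and Lemma 2. ∎

## 4. Codes of more general sizes

Corollary 8(a) needs two codes of size $k$, but it does not need $k$ to be a Hadamard order. We now construct such codes for many $k$.

For $i\ge1$ put $h_i=2(3^{2^i}+1)$. These are Hadamard orders by Paley's theorem, and $h_i<h_{i+1}\le h_i^2$. The numbers $h_i/4$ are odd. They are pairwise coprime, because $3^{2^j}+1\equiv2\pmod{3^{2^i}+1}$ for $j>i$.

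**Lemma 9.** *Let $s=s(4097)$, and let $k$ be a sufficiently large multiple of $8^s$. Let $1\le m\le\exp((\log k)^{4096})$ and $\nu\in\{1,3\}$. Then for some $i\equiv\nu\pmod4$ with $h_ih_{i+1}\le k$, there is a multiplier of shape $(m,h_ih_{i+1})$ and size $k$.*

*Proof.* Take the largest $i\equiv\nu\pmod4$ with $(4h_ih_{i+1})^s\le k$. Then $k<(4h_{i+4}h_{i+5})^s\le h_i^{49s}$. So $h_i$ is large, and $m\le\exp((\log h_i)^{4097})$.

Let $\{h,h'\}=\{h_i,h_{i+1}\}$, in either order. Corollary 8(a) with $J=J'=1$ gives a multiplier of shape $(m,2h)$ and size $(2h)^s$. Since $(2h)^s\ge h^6\ge h'^3$, Lemma 3 gives one of length $h'/2$ with the same size. Lemma 1(2) then gives shape $(m,hh')$.

Thus the shape $(m,h_ih_{i+1})$ occurs with both sizes $(2h_i)^s$ and $(2h_{i+1})^s$. Their greatest common divisor is $8^s$ and their product is at most $k$. Apply Lemma 1(1). ∎

**Proposition 10.** *Let $k_0$ be a sufficiently large power of two. Suppose that $k_j=k_{j-1}m_j$ for $1\le j\le n$, with integers $1\le m_j\le\exp((\log k_{j-1})^{4096})$. Then there are codes of size $k_n$ with lengths $J,J'\le k_n^{\,n}$ and $\gcd(J,J')=16^n$.*

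*Proof.* Start with a Hadamard matrix of order $k_0$. At step $j$, Lemma 9 and Lemma 1(3) change the size from $k_{j-1}$ to $k_j$ and multiply the length by some $h_ih_{i+1}\le k_n$. Use $\nu=1$ at every step to obtain $J$, and $\nu=3$ at every step to obtain $J'$.

Each of $J,J'$ is $16^n$ times an odd number. The first involves only $h_i$ with $i\equiv1,2\pmod4$, and the second only $h_i$ with $i\equiv3,0\pmod4$. So their odd parts are coprime. ∎

## 5. There are many good primes

We fix constants in the following order.

1. Put $y_i=\exp\exp(16^iu_0)$, and let $E_i$ be the set of primes in $(y_{i-1},y_i]$. By Mertens' theorem, $\sigma(E_i)=15\cdot16^{i-1}u_0+O(1)$. Choose $u_0\ge1$ so large that
$$C_1\sum_{i\ge1}e^{-\sigma(E_i)}\le\tfrac14.\tag{3}$$
2. Choose a power of two $k_0\ge y_2$ large enough for Proposition 10.
3. Put $s=s(5\cdot16^4)$.

For large $x$, let $n$ be the largest integer with $16^{2n}u_0\le\frac14\log\log x$. Define the power of two
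$$T=T(x)=(2k_0)^{s+1}16^n\ll(\log\log x)^{1/2}.\tag{4}$$
Call an integer $d$ a *seed for $x$* if $4d$ is a Hadamard order and
$$\exp((\log x)^{1/3})\le d\le x^{1/10}.$$

**Lemma 11.** *Let $x$ be large and $d$ a seed for $x$. Suppose that $N=Tdm\in[x/2,2x]$ and that $m$ has a prime factor $r_i\in E_i$ for each $1\le i\le2n$. Then $N$ is a Hadamard order.*

*Proof.* Put
$$k=k_0r_1r_3\cdots r_{2n-1},\qquad k'=k_0r_2r_4\cdots r_{2n}.$$
Then $\gcd(k,k')=k_0$. We have $r_1,r_2\le k_0$, and
$$r_{i+2}\le y_{i+2}=\exp((\log y_{i-1})^{4096})\le\exp((\log r_i)^{4096}).$$
So Proposition 10 applies to both $k$ and $k'$. For each it gives two codes whose lengths have greatest common divisor $16^n$.

Since $\log y_{2n}\le(\log x)^{1/4}$ and $n\le\log\log x$, the numbers $k,k'$ and the four code lengths are all $\exp(o((\log x)^{1/3}))$.

In the other direction, $k,k'>y_{2n-2}$. The maximality of $n$ gives $\log x<(\log y_{2n-2})^{4\cdot16^4}$. Hence
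$$2x\le\exp\big((\log k)^{5\cdot16^4}\big),$$
and likewise for $k'$.

Write $N=KL$ with
$$K=(2k_0)^sd,\qquad L=2k_016^nm.$$
The number $L/(2k)$ is an integer multiple of $16^n$ lying between $x^{1/2}$ and $2x$. So Corollary 8(a) gives a multiplier of length $L$ and size $(2k)^s$. In the same way there is one of length $L$ and size $(2k')^s$.

These sizes have greatest common divisor $(2k_0)^s$, and their product is at most $d$. Lemma 1(1) gives a multiplier of length $L$ and size $K$. Finally, $K$ is a Hadamard order because $4d$ is. Apply Lemma 1(3). ∎

Let $G(x)$ be the set of good primes in $(x,2x]$, and let $G_d(x)$ consist of those congruent to $1$ modulo $Td$. We claim that, uniformly for any set $D$ of seeds for $x$,
$$\sum_{d\in D}|G_d(x)|\ge\frac{\sigma(D)\,x}{T\log x}-O\Big(\frac{x}{(\log x)^{10}}\Big).\tag{5}$$

To see this, consider the primes $p=Tdm+1$ in $(x,2x]$. By (2) and (3), at most $x/(4\varphi(Td)\log x)$ of them fail the condition on $m$ in Lemma 11. All the others are good, by Lemmas 11 and 4. The main term for the total number of these primes is at least $3x/(4\varphi(Td)\log x)$. The Bombieri–Vinogradov theorem bounds the sum of the errors over $d$. Since $\varphi(Td)\le Td/2$, (5) follows.

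Define
$$\mathcal P(u)=\{p\text{ good}:u<\log\log p\le1.05u\},\qquad\Phi(u)=\sigma(\mathcal P(u)).$$

**Proposition 12.** *$\Phi(u)\to\infty$ as $u\to\infty$.*

*Proof.* **Step 1: an initial bound.** Let $D$ consist of the numbers $(q+1)/2\in(\frac12x^{1/10},x^{1/10}]$ with $q\equiv1\pmod4$ prime. These are seeds by Paley's theorem, and $\sigma(D)\gg1/\log x$. By (4) and (5), for large $x$,
$$\sum_{p\in G(x)}\tau(p-1)\ge\sum_{d\in D}|G_d(x)|\ge\frac{x}{(\log x)^3}.$$
Cauchy–Schwarz and the divisor bound give $|G(x)|\gg x/(\log x)^9$. Taking $\log\log x=u$, we obtain
$$\Phi(u)\ge e^{-10u}\qquad\text{for all large }u.\tag{6}$$

**Step 2: a growth inequality.** Let $u$ be large and put $\sigma_0=1/(8C_1)$. Each prime in $\mathcal P(u)$ exceeds $2/\sigma_0$. So we can choose $D\subset\mathcal P(u)$ such that $\sigma=\sigma(D)$ satisfies
$$\tfrac12\min(\Phi(u),\sigma_0)\le\sigma\le\sigma_0.$$

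Suppose that $2u\le\log\log x\le2.1u$. Then every element of $D$ is a seed for $x$. For distinct $d,d'\in D$ we have $\varphi(Tdd')\ge Tdd'/8$. Applying (2) with $E$ empty gives
$$\sum_{d<d'}|G_d(x)\cap G_{d'}(x)|\le\frac{4C_1\sigma^2x}{T\log x}\le\frac{\sigma x}{2T\log x}.$$
By (6), $\sigma\gg e^{-10u}\ge(\log x)^{-5}$, so the error term in (5) is negligible. Inclusion–exclusion and (4) now give
$$|G(x)|\ge\frac{\sigma x}{4T\log x}\gg\frac{\sigma x}{u^{1/2}\log x}.$$

Sum $|G(x)|/(2x)$ over those $x=2^j$ with $2u\le\log\log x$ and $\log\log2x\le2.1u$. For these $j$ we have $\sum1/j\gg u$. Hence, for an absolute constant $c>0$ and all large $u$,
$$\Phi(2u)\ge c\,u^{1/2}\min(\Phi(u),1).\tag{7}$$

**Step 3: iteration.** Fix $U$ so large that (6) and (7) hold for $u\ge U$ and $cU^{1/2}\ge2$. By induction on $j$,
$$\Phi(2^ju)\ge\min(2^je^{-20U},1)\qquad(U\le u\le2U,\ j\ge0).$$
Thus $\Phi(u)\ge1$ for all large $u$. Then (7) gives $\Phi(u)\gg u^{1/2}$. ∎

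## 6. Proof of Theorems A and B

For large $x$, put $u=\log\log x$ and
$$\mathcal P_1=\mathcal P(0.8u),\qquad\mathcal P_2=\mathcal P(0.85u),\qquad\mathcal P_3=\mathcal P(0.9u).$$
On these sets, $\log\log p/u$ lies in $(0.8,0.84]$, $(0.85,0.8925]$ and $(0.9,0.945]$ respectively. So the sets are disjoint, and all their elements are $x^{o(1)}$.

**Lemma 13.** *Let $x$ be large and $N=2^{25}m\in[x/2,2x]$. If $m$ has a prime factor $p_i\in\mathcal P_i$ for each $i=1,2,3$, then $N$ is a Hadamard order.*

*Proof.* Write $N=KL$ with $K=2^{21}p_3$ and $L=16m/p_3$. For $i=1,2$, put
$$k=4p_i,\qquad\ell=\frac{L}{2k}=\frac{2m}{p_ip_3}.$$
Then $k$ is a Hadamard order and $\ell$ is an even integer with $k\le\ell\le x$. Since $0.8\cdot1.3>1$, we also have $x\le\exp((\log k)^{1.3})$. Corollary 8(b) gives a multiplier of length $L$ and size $(8p_i)^7=2^{21}p_i^7$.

The two sizes have greatest common divisor $2^{21}$. Their product is at most $K$, because $\log p_3>(\log x)^{0.9}$ while $\log p_1,\log p_2\le(\log x)^{0.8925}$. Lemma 1(1) gives a multiplier of length $L$ and size $K$. Since $p_3$ is good, $K$ is a Hadamard order. Apply Lemma 1(3). ∎

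Put
$$\delta(x)=e^{-\Phi(0.8u)}+e^{-\Phi(0.85u)}+e^{-\Phi(0.9u)}.$$
By Lemma 13 and (1),
$$\#\{N\in(x,2x]:2^{25}\mid N,\ N\text{ is not a Hadamard order}\}\ll\delta(x)\,x.\tag{8}$$
By Lemmas 13 and 4, and (2) with $M=2^{25}$,
$$\#\{p\in(x,2x]:p\equiv1\ (2^{25}),\ p\text{ is not good}\}\ll\delta(x)\frac{x}{\log x}.\tag{9}$$

Proposition 12 shows that $\delta(x)\to0$. So (9) and the prime number theorem modulo $2^{25}$ give $|G(x)|\gg x/\log x$ for all large $x$. Summing over dyadic intervals improves Proposition 12 to $\Phi(u)\gg u$. Therefore $\delta(x)\ll(\log x)^{-\eta}$ for some absolute $\eta>0$.

Insert this bound in (8) and (9) and sum over dyadic intervals. This proves Theorems A and B. ∎
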